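\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qq}{\mathsf{q}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\db}{\bar\partial}
\newcommand{\Dn}{\mathcal{D}_0}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{CLT and perfect screening for the two-dimensional two-component plasma}
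\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the two-dimensional two-component plasma is a conductor at every inverse temperature $0<\beta<2$, which is the whole range where a gas of point charges is stable. For the grand canonical gas with grounded walls, and for its thermodynamic limit, smooth linear statistics of the charge satisfy a central limit theorem with variance $\frac1{2\pi\beta}\int|\nabla u|^2$. The electric potential converges to the Gaussian free field and the Stillinger--Lovett sum rule holds. We assume neither small $\beta$ nor decay of correlations. The proof starts from a change of variables in the partition function, as for $\beta$-ensembles at high temperature. The resulting loop equation is solved by inverting $\db$. Its entropic term is controlled by a correlation inequality and its anisotropy term by reflection positivity, which yields a rigorous form of Zamolodchikov's $c$-theorem for this model.
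\end{abstract}

\tableofcontents

\section{Introduction and main result}

\subsection{Setting of the problem}

The two-component plasma is a gas of point charges $\pm1$ in the plane, which we identify with $\C$. We call \emph{container} a bounded open set $D$ with smooth boundary, not necessarily connected. Its Dirichlet Green function is written $g_D(x,y)=-\ln|x-y|+h_D(x,y)$. When the walls are grounded, charges $q_1,\dots,q_n\in\{\pm1\}$ placed at $x_1,\dots,x_n\in D$ have energy
\[
H_D=\sum_{i<j}q_iq_j\,g_D(x_i,x_j)+\frac12\sum_jh_D(x_j,x_j).
\]
The plasma with inverse temperature $\beta$ and activity $z>0$ is the probability measure
\begin{equation}\label{eq:gas}
\P_{D,z}=\frac1{\mathcal Z_{D,z}}\sum_{n\ge0}\frac{z^n}{n!}\sum_{q\in\{\pm1\}^n}e^{-\beta H_D}\,dx_1\cdots dx_n .
\end{equation}
Two opposite charges at distance $r$ carry a weight $r^{-\beta}$, so the partition function is infinite for $\beta\ge2$. \textbf{Throughout the paper, $\beta\in(0,2)$ is fixed.} We are interested in the linear statistics of the charge and of the particle number, and in the rescaled electric potential:
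\[
\qq(u)=\sum_jq_ju(x_j),\qquad \nn(u)=\sum_ju(x_j),\qquad U(x)=\beta\sum_jq_jg_D(x,x_j).
\]
We write $U(f)=\int Uf$. The dilation $x\mapsto Rx$ maps $\P_{D,zR^\kappa}$ to $\P_{RD,z}$, where
\[
\kappa=2-\beta/2 .
\]
Large scales and large activities are therefore the same thing, and $\beta$ is the only true parameter.

The following statement goes back in substance to \cite{Fro,FP}. We recall its proof in Section \ref{sec:SG}.

\begin{proposition}\label{prop:limit}
The partition function is finite. As $D\uparrow\C$, the gas $\P_{D,z}$ converges, together with its correlation functions and the Laplace transforms of its local statistics, to a process $\P_z$ which is invariant under isometries and has density $n_z\in(0,\infty)$.
\end{proposition}

In particular there is a locally integrable radial function $s_z$, the \emph{charge correlation}, such that
\begin{equation}\label{eq:defs}
\E_z[\qq(u)^2]=n_z\int u^2+\iint s_z(x-y)u(x)u(y)\,dx\,dy .
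\end{equation}
It is classical that this variance is at most
\[
\sigma^2(u)=\frac1{2\pi\beta}\int|\nabla u|^2 .
\]
The gas is a \emph{conductor} if the bound is attained at large scales, and a \emph{dielectric} if only a fraction of it is. The plasma is predicted to be a conductor for all $\beta<2$. Our purpose is to prove this.

\subsection{Connection with the literature}

\paragraph{Screening} The condition for perfect screening was formulated by Stillinger and Lovett \cite{SL} as a sum rule for the second moment of $s_z$. Martin and Gruber \cite{MG} derived it from the equilibrium equations under clustering hypotheses. Exponential clustering was proved at weak coupling by Brydges and Federbush \cite{BF} in dimension three, and by Yang \cite{Yan} in dimension two for sufficiently small $\beta$. At the other end of our range, the renormalized model at $\beta=2$ is a theory of massive free fermions, see \cite{CJ} and the rigorous treatment of Bauerschmidt and Webb \cite{BW}. Between these two regimes there are exact but non-rigorous results based on integrability \cite{ST}. As far as we know, no proof that the gas is a conductor was available there. Stability for $\beta<2$ was shown in \cite{Fro,GP}, and a large deviation principle in \cite{LSZ}.

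\paragraph{The Kosterlitz--Thouless transition} With a short-distance cutoff the gas exists for all $\beta$. At low activity it is expected to be a conductor for $\beta<4$ and a dielectric for $\beta>4$ \cite{KT}. The dielectric phase was constructed by Fr\"ohlich and Spencer \cite{FS}. We refer to \cite{Fal} for the transition line and to \cite{BS} for the formation of dipoles when $\beta\ge2$. The existence of this phase shows that screening does not follow from the equilibrium equations alone.

\paragraph{CLTs for one-component gases} Johansson \cite{Joh} introduced changes of variables in the partition function to prove central limit theorems for log-gases. When the temperature is proportional to the number of particles, the Jacobian contributes at the same order as the interaction. This regime was treated by Hardy and Lambert \cite{HL} on the circle and by Dworaczek Guera and Memin \cite{DM} on the line. In \cite{DM}, the master operator is split into an entropic part and an interaction part, and is inverted using the positivity of both in a suitable Hilbert space. From that work we take the use of a change of variables in which the Jacobian term is kept. Recent estimates for the same regime in higher dimension can be found in \cite{DGR}. For the two-dimensional one-component plasma, the CLT with variance $\sigma^2(u)$ holds at all temperatures \cite{LS,BBNY}. These proofs move charge by transporting the particles. In a neutral two-component gas, a common transport of all the particles moves no charge on average, so they do not apply.

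\paragraph{Link with quantum field theory} The plasma is dual to the massless sine-Gordon field, with coupling $2\pi\beta\in(0,4\pi)$ in the usual normalization. Two ideas from physics guide our proof. The first is Zamolodchikov's $c$-theorem \cite{Zam}, in the spectral form of \cite{CFL}: the central charge decreases from small to large scales. A related sum rule for the plasma is derived formally in \cite{JKS}. The second is that a unitary theory containing a free current has central charge at least one \cite{GKO}. The projection on massless states used in Section \ref{sec:wick} is a Euclidean version of Buchholz's analysis of two-dimensional waves \cite{Buc}. Reflection positivity and rotation invariance are also combined in \cite{DKLM} to obtain Gaussian limits in the six-vertex model.

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $0<\beta<2$.
\begin{enumerate}
\item[(i)] For all $z>0$ and $u\in\mathcal C_c^\infty(\C,\R)$,
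\[
\E_z\Big[\exp\Big(\sum_jq_j\,u(x_j/R)\Big)\Big]\underset{R\to\infty}{\longrightarrow}\exp\Big(\frac{\sigma^2(u)}2\Big).
\]
The same holds under $\P_{D,z}$, uniformly over the containers $D$ that contain the support of $u(\cdot/R)$. In particular $\qq(u(\cdot/R))$ converges in law to $\mathcal N(0,\sigma^2(u))$.
\item[(ii)] In any container $D$, the potential converges to the Gaussian free field: for all $f\in\mathcal C_c^\infty(D,\R)$,
\[
\E_{D,z}\big[e^{U(f)}\big]\underset{z\to\infty}{\longrightarrow}\exp\Big(\frac\beta2\iint f(x)g_D(x,y)f(y)\,dx\,dy\Big).
\]
\item[(iii)] For all $z>0$ we have $s_z\le0$ almost everywhere, and the Stillinger--Lovett sum rules hold:
\[
\int s_z(x)\,dx=-n_z,\qquad \int|x|^2s_z(x)\,dx=-\frac2{\pi\beta}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The uniformity in (i) covers the macroscopic scale and all mesoscopic scales. Under $\P_z$ the walls are sent to infinity first, so the screening is a property of the bulk.
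\item As a consequence, the logarithmic interaction between two external charges disappears, even if they are not integers. See Corollary \ref{cor:external}.
\item We do not prove exponential decay of correlations, and the argument gives no rate of convergence. We do not treat insulating walls, the canonical ensemble, or the renormalized models with $2\le\beta<4$.
\end{enumerate}
\end{remark}

\subsection{Strategy}

Let $\varphi$ be the sine-Gordon field dual to the gas. The covariances of $\varphi$ and of $U$ add up to that of the Gaussian free field. Correlation inequalities show that at large scales $\varphi$ carries a fixed fraction $\xi\in[0,1]$ of the total. This number is the inverse of the dielectric constant, and Theorem \ref{thm:main} reduces to $\xi=0$.

Set $J=\ii\sqrt{2/\beta}\,\partial\varphi$ and, formally, $T=J^2$. The change of variables $x_j\mapsto x_j+sv(x_j)$ gives the loop equation
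\begin{equation}\label{eq:loopintro}
\av{T(\db v)\,\varphi(f)^2}=-2\pi\Big(1-\frac\beta4\Big)m_f(\partial v)-4\pi\av{\partial\varphi(vf)\,\varphi(f)} .
\end{equation}
The left-hand side comes from the anisotropy term $\sum q_iq_j\frac{v(x_i)-v(x_j)}{x_i-x_j}$. The measure $m_f$ comes from the Jacobian and is the entropic term. As in \cite{DM}, we keep the entropic term. We use that it has a sign, and then invert the operator acting on $v$, which here is $\db$. In \cite{DM} the anisotropy is an error term, removed by concentration. In a neutral gas it is the leading term, and we need a sharp bound on it.

The sign of $m_f$ implies that its mass tends to zero along a sequence of large scales. So \eqref{eq:loopintro} shows that $\av{TJJ}$ is asymptotically $\xi$ times its value for the free field. In the Hilbert space given by reflection positivity, we prove that the norm of $JJ$ is also asymptotically $\xi$ times its free value. If $\xi>0$, the factor $\xi$ cancels in the Cauchy--Schwarz inequality, and the norm of $T$ at large scales is at least the free one. But this norm, suitably rescaled, decreases with the scale and starts from the free value. It must then be constant, which forces $\db T=0$. By \eqref{eq:loopintro}, distinct charges would be uncorrelated, and this is impossible in a Coulomb gas.

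\medbreak
\textbf{Plan of the paper.} Section \ref{sec:SG} contains the sine-Gordon representation, the thermodynamic limit and the bound on the entropic term. The loop equation is derived in Section \ref{sec:loop}. We bound the anisotropy term in Section \ref{sec:RP} and compute the four-point function of $J$ at large scales in Section \ref{sec:wick}. In Section \ref{sec:inv} we invert $\db$ and prove that $\xi=0$. Theorem \ref{thm:main} is deduced in Section \ref{sec:end}. Appendix \ref{app} recalls a stability estimate.

We use $\partial=\frac12(\partial_1-\ii\partial_2)$, so that $\db(1/x)=\pi\delta_0$. The pairing of a distribution with a test function is bilinear. The letter $K$ denotes constants that may change from line to line.

\section{Sine-Gordon representation, proof of Proposition \ref{prop:limit}}\label{sec:SG}

\subsection{The representation}

Let $\varphi$ be the centered Gaussian field with covariance $C_D=\beta g_D$, and let $\mathsf E$ be its expectation. Let $\omega_{x,\eps}$ be the uniform probability measure on the circle of center $x$ and radius $\eps$. With $D_\eps=\{x\in D:\dist(x,\partial D)>\eps\}$, set
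\[
V_\eps=2z\,\eps^{-\beta/2}\int_{D_\eps}\cos\varphi(\omega_{x,\eps})\,dx .
\]
Expanding the exponential shows that $\mathsf E[e^{V_\eps}]$ is the partition function of a gas in $D_\eps$. Its energy $H_D^\eps$ is obtained from $H_D$ by averaging each $g_D(x_i,x_j)$ over the two circles.

\begin{lemma}\label{lem:stab}
There are functions $w_n$ on $D^n$, independent of $\eps$, such that $e^{-\beta H_D}\le w_n$ on $D^n$, $e^{-\beta H_D^\eps}\le w_n$ on $D_\eps^n$, and $\int w_n\le K^nn^{\beta n/4}$.
\end{lemma}

The proof is in Appendix \ref{app}. It follows that $\mathcal Z_{D,z}<\infty$, that the number of particles has all exponential moments, and that $\sup_\eps\mathsf E[e^{pV_\eps}]<\infty$ for all $p>0$. An averaged Green function lies between $0$ and $g_D$, so $\mathsf E[V_\eps V_{\eps'}]$ converges by dominated convergence. Hence $V_\eps$ has a limit $V$ in $L^2$, and $e^{V_\eps}\to e^V$ in every $L^p$, $p<\infty$. The sine-Gordon measure is
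\[
\av{\,\cdot\,}_{D,z}=\mathcal Z_{D,z}^{-1}\,\mathsf E[\,\cdot\;e^V].
\]
Let $f\in\mathcal C_c^\infty(D,\C)$ and let $Y$ be a polynomial in the field tested against smooth functions. Expanding $e^{V_\eps}$, completing the square and letting $\eps\to0$, we get
\begin{equation}\label{eq:duality}
\av{Y(\varphi)e^{\ii\varphi(f)}}_{D,z}=e^{-\frac12C_D(f,f)}\,\E_{D,z}\Big[e^{-U(f)}\,\mathsf E\,Y(\varphi+\ii U+\ii C_Df)\Big].
\end{equation}
Both $\varphi$ and $U$ have symmetric laws. For real $f$, put $F_{D,z}(f)=\av{e^{\ii\varphi(f)}}_{D,z}$ and $Q_{D,z}(f)=\av{\varphi(f)^2}_{D,z}$. Taking $Y=1$ and real or imaginary test functions in \eqref{eq:duality} gives
\begin{gather}
\E_{D,z}[e^{U(f)}]=e^{\frac12C_D(f,f)}F_{D,z}(f),\qquad \E_{D,z}[U(f)^2]+Q_{D,z}(f)=C_D(f,f),\label{eq:laplace}\\
\E_{D,z}[e^{U(f)}]\le e^{\frac12C_D(f,f)},\qquad \av{e^{\varphi(f)}}_{D,z}\le e^{\frac12C_D(f,f)}.\label{eq:gauss}
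\end{gather}
Linear statistics of the charge are a special case. For $u\in\mathcal C_c^\infty(D,\R)$,
\begin{equation}\label{eq:fu}
f=-\frac{\Delta u}{2\pi\beta}\quad\Longrightarrow\quad U(f)=\qq(u),\qquad C_D(f,f)=\sigma^2(u).
\end{equation}

We extend $F_{D,z}$ to arguments $a=f+\sum_{j\le k}q_j\delta_{x_j}$. To do so, replace $V$ by $V_\eps$ and $\delta_{x_j}$ by $\omega_{x_j,\eps}$, multiply by $\eps^{-\beta k/2}$ and let $\eps\to0$. By Lemma \ref{lem:stab} the limit exists for almost all $(x_j)$. The same expansion shows that
\begin{equation}\label{eq:corr}
z^kF_{D,z}(a)/F_{D,z}(f)
\end{equation}
is the $k$-point correlation function of the tilted gas $\P^f_{D,z}\propto e^{-U(f)}\P_{D,z}$.

\subsection{Correlation inequalities and thermodynamic limit}

The next lemma follows from Ginibre's duplication argument \cite{Gin,FP}. Inequality \eqref{eq:product} is the analogue of the one proved in \cite{RS} for Gaussian measures on lattices.

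\begin{lemma}\label{lem:ginibre}
For $a$ as above, $F_{D,z}(a)$ is nondecreasing in $z$ and nonincreasing in $D$. For smooth real $b$,
\begin{equation}\label{eq:product}
F_{D,z}(a)^2F_{D,z}(b)^2\le F_{D,z}(a+b)\,F_{D,z}(a-b).
\end{equation}
\end{lemma}

\begin{proof}
Consider any centered Gaussian field, weighted by $\exp\int\cos\varphi(c)\,\lambda(dc)$ for a finite positive measure $\lambda$. Its characteristic functional $F$ is positive, as one sees by expanding the weight. Take two independent copies and set $\alpha=(\varphi+\varphi')/2$, $\alpha'=(\varphi-\varphi')/2$. Before weighting, $\alpha$ and $\alpha'$ are independent and have the same law. Moreover
\[
\cos\varphi(c)+\cos\varphi'(c)=2\cos\alpha(c)\cos\alpha'(c).
\]
Expanding the weight shows that the kernel
\[
(u,v)\mapsto\av{e^{\ii\alpha(u)}e^{-\ii\alpha'(v)}}=F\Big(\frac{u-v}2\Big)F\Big(\frac{u+v}2\Big)
\]
is positive semidefinite. The Cauchy--Schwarz inequality with $u=a+b$ and $v=a-b$ gives \eqref{eq:product}.

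By the arithmetic-geometric mean inequality, $\Cov(\cos\varphi(a),\cos\varphi(b))\ge0$. So $F(a)$ increases with $\lambda$, and in particular with $z$. Letting $b$ tend to zero along a ray, we also get $\Cov(\cos\varphi(a),\varphi(b)^2)\le0$. In finite dimension, this says that $F(a)$ increases when a nonnegative form is added to the inverse covariance. Approximating $\lambda$ by finite sums and covariance matrices by invertible ones, we conclude that $F(a)$ increases when the covariance decreases.

Now let $D\subset D'$. In the regularized model on $D'$, replace $C_{D'}$ by the smaller covariance $C_D$, extended by zero. The circles outside $\overline D$ then contribute a constant to $V_\eps$. Those meeting $\partial D$ contribute $O(\eps^{1-\beta/2})$, which tends to zero. This proves the monotonicity in $D$. All the inequalities pass to the limit $\eps\to0$, since both sides carry the same power of $\eps$.
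\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
By Lemma \ref{lem:ginibre}, $F_{D,z}$ decreases to a limit $F_z$ which does not depend on the exhaustion. It is therefore invariant under isometries. By \eqref{eq:corr} with $f=0$, the correlation functions decrease as well. In a fixed disc they are dominated by those of a fixed container, so the number of particles in this disc has exponential moments of all orders, uniformly in large $D$. This gives the convergence. Finally, monotonicity in $z$ gives $F_z(\delta_x-\delta_y)\ge|x-y|^{-\beta}$. The limiting process is thus not empty, and $n_z>0$.
\end{proof}

Let $\Dn$ be the space of $f\in\mathcal C_c^\infty(\C,\R)$ with $\int f=0$. For $f\in\Dn$, the explicit Green function of a disc shows that $C_D(f,f)$ increases to
\[
C(f,f)=-\beta\iint f(x)f(y)\ln|x-y|\,dx\,dy=\frac\beta{2\pi}\int\frac{|\hat f(k)|^2}{|k|^2}\,dk .
\]
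By \eqref{eq:gauss} and Minlos' theorem, the restriction of $F_z$ to $\Dn$ defines the law $\av\cdot_z$ of a random distribution modulo constants. All moments converge as $D\uparrow\C$, and for every test vector field $G$,
\begin{equation}\label{eq:subg}
\av{e^{\varphi(\operatorname{div}G)}}_z\le e^{\pi\beta\|G\|_{L^2}^2}.
\end{equation}
We write $Q_z(f)=\av{\varphi(f)^2}_z$ and $f_R=R^{-2}f(\cdot/R)$. For an open set $O$, let $\mathcal F(O)$ be the $\sigma$-algebra generated by the $\varphi(f)$ with $f\in\Dn$ supported in $O$, and let $\mathcal F_+=\mathcal F(\{\re x>0\})$. Translation by $a$ is denoted by $\tau_a$. Finally, let $\theta x=-\bar x$, and for a random variable $A$ let $A^*(\varphi)=\overline{A(\varphi\circ\theta)}$.

\begin{lemma}[Properties of the limiting field]\label{lem:field}
The law $\av\cdot_z$ is invariant under isometries and has the following properties.
\begin{enumerate}
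\item[(a)] Scaling: $(\varphi(f_R))_{f\in\Dn}$ under $\av\cdot_z$ has the law of $(\varphi(f))_{f\in\Dn}$ under $\av\cdot_{zR^\kappa}$.
\item[(b)] Reflection positivity: $\av{A^*A}_z\ge0$ for all $A\in L^2(\mathcal F_+)$.
\item[(c)] It is mixing under translations.
\item[(d)] As $z\to0$ it converges, with all moments, to the Gaussian field with covariance $C$.
\item[(e)] There is $\xi\in[0,1]$ such that $Q_z(f)\downarrow\xi\,C(f,f)$ as $z\to\infty$, for all $f\in\Dn$.
\end{enumerate}
\end{lemma}

\begin{proof}
Point (a) follows from the scaling of \eqref{eq:gas}. For (b), let $D$ be a disc centered at $0$. The Gaussian field in $D$ is reflection positive by its Markov property. The circles meeting the imaginary axis contribute $O(\eps^{1-\beta/2})$ to $V_\eps$, so $V=V_++V_+^*$, where $V_+$ depends on the right half-disc only. Hence $\av\cdot_{D,z}$ is reflection positive. This passes to the limit for linear combinations of the $e^{\ii\varphi(f)}$, and these are dense.

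For (c), let $f,f'\in\Dn$. Comparing with a container made of two large disjoint discs gives
\[
\limsup_{|a|\to\infty}F_z(f\pm\tau_af')\le F_z(f)F_z(f').
\]
By \eqref{eq:product}, both quantities then converge to $F_z(f)F_z(f')$.

For (d), we have $e^{-C(f,f)/2}\le F_z(f)\le F_{D,z}(f)$. Let $z\to0$ and then $D\uparrow\C$. The moments converge by \eqref{eq:gauss}.

For (e), $Q_z$ decreases in $z$ by Lemma \ref{lem:ginibre}. Its limit is a translation invariant quadratic form between $0$ and $C$. It is therefore obtained from $C$ by inserting a Fourier multiplier with values in $[0,1]$. This multiplier is invariant under rotations and, by (a), under dilations. So it is constant.
\end{proof}

\subsection{Bound on the entropic term}

For $f\in\Dn$, define a measure on $D$ by
\[
m^D_{f,z}(u)=\Cov_{D,z}\big(\nn(u),U(f)^2\big)=\frac{d^2}{dt^2}\Big|_{t=0}\E^{tf}_{D,z}[\nn(u)].
\]

\begin{lemma}\label{lem:m}
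As $D\uparrow\C$, $m^D_{f,z}$ converges vaguely to a nonnegative measure $m_{f,z}$, and
\begin{equation}\label{eq:mass}
\int_0^\infty m_{f,z}(\C)\,\frac{dz}z\le C(f,f).
\end{equation}
Moreover, if $u,w\in\mathcal C_c^\infty(\C,\R)$ and $f=-\Delta w/(2\pi\beta)$, then
\begin{equation}\label{eq:response}
\E_z[\qq(u)\qq(w)]^2\le n_z\|u\|_{L^1}\;m_{f,z}(|u|).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:corr}, the density of positive charges under $\P^{tf}_{D,z}$ is $p_t(x)=zF_{D,z}(\delta_x+tf)/F_{D,z}(tf)$. The density of negative charges is $p_{-t}(x)$. Inequality \eqref{eq:product} reads $p_tp_{-t}\ge p_0^2$. At second order in $t$ this gives
\[
(2\dot p_0)^2\le(2p_0)(2\ddot p_0).
\]
Here $2p_0$ is the particle density, $2\ddot p_0$ is the density of $m^D_{f,z}$, and $\int2\dot p_0u=-\E_{D,z}[\qq(u)U(f)]$. So $m^D_{f,z}\ge0$, and by the Cauchy--Schwarz inequality
\[
\E_{D,z}[\qq(u)U(f)]^2\le\E_{D,z}[\nn(|u|)]\;m^D_{f,z}(|u|).
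\]
The total mass of $m^D_{f,z}$ is $z\partial_z\E_{D,z}[U(f)^2]$. By \eqref{eq:laplace}, its integral against $dz/z$ is at most $C(f,f)$.

For continuous $u$ with compact support, the entire functions $t\mapsto\E_{D,z}[\nn(u)e^{-tU(f)}]$ and $t\mapsto\E_{D,z}[e^{-tU(f)}]$ are locally bounded uniformly in large $D$. They converge for real $t$ by Lemma \ref{lem:ginibre}. By Vitali's theorem their derivatives converge, and so does $m^D_{f,z}(u)$. We obtain \eqref{eq:mass} from Fatou's lemma and \eqref{eq:response} from \eqref{eq:fu}.
\end{proof}

\section{Change of variables and loop equation}\label{sec:loop}

Fix a smooth radial probability density $\rho$ supported in the open unit disc, and let $\rho_\eps=\eps^{-2}\rho(\cdot/\eps)$. Define
\[
J=\ii\sqrt{2/\beta}\;\partial\varphi,\qquad J_\eps=J*\rho_\eps,\qquad T_\eps(x)=J_\eps(x)^2,\qquad T_\eps(g)=\int gT_\eps .
\]
The normalization is chosen so that the Gaussian field with covariance $C$ satisfies
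\begin{equation}\label{eq:free}
\av{J(x)J(y)}=(x-y)^{-2}\qquad(x\ne y).
\end{equation}
We have $J_\eps(x)^*=J_\eps(\theta x)$, and $\av{T_\eps(x)}_z=0$ by rotation invariance.

\begin{proposition}[Loop equation]\label{prop:loop}
For $f\in\Dn$ and $g\in\mathcal C_c^\infty(\C,\C)$, the limit
\[
\mathcal T_{f,z}(g)=\lim_{\eps\to0}\av{T_\eps(g)\,\varphi(f)^2}_z
\]
exists. For all $v\in\mathcal C_c^\infty(\C,\C)$,
\begin{equation}\label{eq:loop}
\mathcal T_{f,z}(\db v)=-2\pi\Big(1-\frac\beta4\Big)m_{f,z}(\partial v)-4\pi\av{\partial\varphi(vf)\,\varphi(f)}_z .
\end{equation}
\end{proposition}

\begin{proof}
Let $D$ be a large disc centered at $0$. Then $\partial_x\partial_yh_D=0$, and the logarithmic part of $g_D$ is invariant under rotations, so $\mathsf E\,T_\eps(x)=0$. Put $W=U+tC_Df$. By \eqref{eq:duality},
\begin{equation}\label{eq:TA}
\av{T_\eps(g)e^{\ii t\varphi(f)}}_{D,z}=\frac2\beta\,e^{-\frac{t^2}2C_D(f,f)}\,\E_{D,z}\big[e^{-tU(f)}A_\eps(g)\big],\qquad A_\eps(g)=\int g\,(\partial W*\rho_\eps)^2 .
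\end{equation}

\emph{Step 1: $A_\eps(g)$ has a limit $A(g)$ in $L^2(\P_{D,z})$, uniformly in large $D$ and in bounded $t\in\C$.} Let $B$ be a disc containing all points at distance at most $3$ from $\supp g$, and let $N_B$ be the number of particles in $B$. Write $\partial U=e_{\rm in}+e_{\rm out}$, where
\[
e_{\rm in}(x)=-\frac\beta2\sum_{x_j\in B}\frac{q_j}{x-x_j}.
\]
The function $e_{\rm out}$ is holomorphic in $B$. Within distance $1$ of $\supp g$ it therefore equals $\partial U*\rho-e_{\rm in}*\rho$. By \eqref{eq:gauss} and the moment bounds on $N_B$, its values there are bounded in every $L^p$, uniformly in $D$. By the mean value property, so is $S=\sup_{\supp g}|e_{\rm out}|$.

On $\supp g$ we have $e_{\rm out}*\rho_\eps=e_{\rm out}$. The function $\partial C_Df$ is bounded in $\mathcal C^1(B)$ uniformly in $D$, and $\|e_{\rm in}*\rho_\eps-e_{\rm in}\|_{L^1}\le K\eps N_B$. So all the terms of $A_\eps(g)$, except the one quadratic in $e_{\rm in}$, differ from their limits by at most $K\eps(1+N_B)(1+S)$.

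The remaining term is $\frac{\beta^2}4\sum_{x_i,x_j\in B}q_iq_jk_\eps(x_i,x_j)$, where $k_\eps=k*(\rho_\eps\otimes\rho_\eps)$ and
\[
k(x,y)=\int\frac{g(w)\,dw}{(w-x)(w-y)}=-\pi\,\frac{v_g(x)-v_g(y)}{x-y},\qquad v_g=\frac1{\pi x}*g .
\]
The kernel $k$ is bounded, and continuous off the diagonal. By Taylor expansion and radial symmetry, $k_\eps(x,x)\to-\pi\partial v_g(x)$ uniformly on $B$. The sum of the $|k_\eps-k|(x_i,x_j)$ over distinct particles in $B$ is at most $KN_B^2$. By Lemma \ref{lem:ginibre}, its expectation is at most the one in a fixed container, which tends to zero by dominated convergence. Together with the moment bounds on $N_B$, this proves the claim.

It follows that \eqref{eq:TA} converges as $\eps\to0$, locally uniformly in $t$ and uniformly in $D$. We may thus differentiate the limit in $t$, and exchange $\eps\to0$ with $D\uparrow\C$. In particular $\mathcal T_{f,z}(g)$ exists.

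\emph{Step 2: the value of $A(\db v)$.} From now on $t$ is real. Since $\db\partial W=-\frac{\pi\beta}2(\qq+tf)$, an integration by parts gives
\[
A_\eps(\db v)=\pi\beta\int v\,(\partial W*\rho_\eps)\,\big((\qq+tf)*\rho_\eps\big).
\]
In this integral, the interaction of the $j$-th charge with its own singular field equals
\[
-\frac\beta4\iint\frac{v(x_j+y)-v(x_j+y')}{y-y'}\,\rho_\eps(y)\rho_\eps(y')\,dy\,dy'\underset{\eps\to0}{\longrightarrow}-\frac\beta4\,\partial v(x_j).
\]
Let $W_j=W+\beta q_j\ln|\cdot-x_j|$, which is smooth near $x_j$. We obtain
\begin{equation}\label{eq:Avalue}
A(\db v)=\pi\beta\Big(\sum_jq_jv(x_j)\,\partial W_j(x_j)-\frac\beta4\,\nn(\partial v)+t\int vf\,\partial W\Big).
\end{equation}

\emph{Step 3: the change of variables.} Fix $n$ and the signs. In $\int_{D^n}e^{-\beta H_D-tU(f)}$, substitute $x_j\mapsto x_j+sv(x_j)$, which is a diffeomorphism of $D$ for small $s\in\C$. Apply the complex derivative $\partial_s$ at $s=0$. The Jacobian contributes $\nn(\partial v)$ and the exponent contributes $-\sum_jq_jv(x_j)\partial W_j(x_j)$. The singular terms of the last sum combine into the bounded quotients $(v(x_i)-v(x_j))/(x_i-x_j)$. This justifies the differentiation and bounds the result by $Kn^2$. Summing over $n$ and the signs,
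\[
\E^{tf}_{D,z}\Big[\sum_jq_jv(x_j)\,\partial W_j(x_j)\Big]=\E^{tf}_{D,z}[\nn(\partial v)].
\]
With \eqref{eq:TA} and \eqref{eq:Avalue}, this gives
\[
\lim_{\eps\to0}\frac{\av{T_\eps(\db v)e^{\ii t\varphi(f)}}_{D,z}}{F_{D,z}(tf)}=2\pi\Big(1-\frac\beta4\Big)\E^{tf}_{D,z}[\nn(\partial v)]+2\pi t\,\E^{tf}_{D,z}\Big[\int vf\,\partial W\Big].
\]
By \eqref{eq:duality}, the last expectation is $t\av{\partial\varphi(vf)\varphi(f)}_{D,z}+O(t^2)$. The second derivative of the left-hand side at $t=0$ is the limit of $-\Cov(T_\eps(\db v),\varphi(f)^2)$. Letting $D\uparrow\C$ and using $\av{T_\eps}_z=0$, we get \eqref{eq:loop}.
\end{proof}

\section{Reflection positivity and bound on the anisotropy term}\label{sec:RP}

We recall the Osterwalder--Schrader construction, see \cite{OS} and \cite[Section 6.1]{GJ}. Fix $z$. The form $(A,B)=\av{A^*B}_z$ is nonnegative on $L^2(\mathcal F_+)$. Let $\mathsf H$ be the Hilbert space obtained by quotient and completion. Its norm, written $\|\cdot\|$ or $\|\cdot\|_z$, is at most the $L^2$ norm. Let $\Omega$ be the class of the constant $1$. There are commuting self-adjoint operators $H\ge0$ and $P$ such that $\tau_{t+\ii y}$ acts on $\mathsf H$ as $e^{-tH+\ii yP}$ for $t\ge0$. Setting $P_\pm=(H\mp P)/2$, this reads
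\begin{equation}\label{eq:semigroup}
\tau_a=e^{-aP_+-\bar aP_-}\qquad(\re a\ge0).
\end{equation}
Since the field is mixing, $\ker H=\C\Omega$. The next lemma is the usual spectral condition. We include a proof adapted to our setting.

\begin{lemma}\label{lem:spectrum}
The operators $P_+$ and $P_-$ are nonnegative.
\end{lemma}

\begin{proof}
Every compact subset of the right half-plane lies in a disc contained in this half-plane. By Fourier decomposition under rotations, it suffices to study the joint spectral measure $\mu$ of $(H,P)$ in a vector $\tau_rA$, where $A\in L^2(\mathcal F(\{|x|<r\}))$ is an eigenvector of the rotations about $0$.

The function $\Gamma(a)=\av{A^*\tau_aA}_z$ then satisfies $\Gamma(e^{\ii\alpha}a)=e^{\ii k\alpha}\Gamma(a)$ for some integer $k$. For $t>2r$,
\[
\int e^{-(t-2r)E+\ii yp}\,d\mu(E,p)=\Gamma(t+\ii y)=\Big(\frac{t+\ii y}{t-\ii y}\Big)^{k/2}\int e^{-(\sqrt{t^2+y^2}-2r)E}\,d\mu(E,p).
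\]
Fix $\lambda\in(0,1)$. For large $t$, the right-hand side extends holomorphically in $y$ to a neighborhood of the disc $|y|\le\lambda t$, and is bounded on this disc uniformly in $t$. When the Fourier transform of a finite positive measure extends holomorphically to a disc about $0$, the extension gives its Laplace transform on the imaginary diameter \cite[Section 7.1]{Luk}. Hence $\int e^{-(t-2r)E+\lambda t|p|}d\mu$ stays bounded as $t\to\infty$. So $\lambda|p|\le E$ holds $\mu$-almost everywhere, and we let $\lambda\to1$.
\end{proof}

By Lemma \ref{lem:spectrum}, we can treat $a$ and $\bar a$ in \eqref{eq:semigroup} as independent variables with positive real parts. Rotation invariance then converts a dilation into a change of the second variable alone.

\begin{lemma}\label{lem:boost}
Let $c>0$ and let $\Phi(\zeta,\eta)$ be holomorphic on $\{\re\zeta_j>c,\ \re\eta_j>c\}\subset\C^m\times\C^m$. Assume that $\Phi(e^{\ii\alpha}\zeta,e^{-\ii\alpha}\bar\zeta)=e^{-\ii k\alpha}\Phi(\zeta,\bar\zeta)$ whenever both sides are defined. Then for $R\ge1$ and $\re\zeta_j>c$,
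\[
R^k\,\Phi(R\zeta,R\bar\zeta)=\Phi(\zeta,R^2\bar\zeta).
\]
\end{lemma}

\begin{proof}
The holomorphic function $(\zeta\cdot\partial_\zeta-\eta\cdot\partial_\eta+k)\Phi$ vanishes on $\{\eta=\bar\zeta\}$, hence everywhere. So $s^k\Phi(s\zeta,R^2\bar\zeta/s)$ does not depend on $s\in[1,R]$.
\end{proof}

\begin{proposition}[Bound on the anisotropy term]\label{prop:c}
For real $a>\eps$ and $R\ge1$,
\begin{equation}\label{eq:monotone}
R^2\,\|T_\eps(Ra)\|=\big\|e^{-(R^2-1)aP_-}T_\eps(a)\big\|.
\end{equation}
Moreover,
\begin{equation}\label{eq:UV}
\lim_{\eps\to0}\ \sup_{a\ge2\eps}\ a^4\|T_\eps(a)\|^2=\frac18 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\psi=T_\eps(\eps)\in\mathsf H$ and $\Phi(\zeta,\eta)=(\psi,e^{-(\zeta-2\eps)P_+-(\eta-2\eps)P_-}\psi)$. Then $\Phi(\zeta,\bar\zeta)=\av{T_\eps(0)T_\eps(\zeta)}_z$. By rotation invariance, Lemma \ref{lem:boost} applies with $k=4$. Taking $\zeta=2a$ gives \eqref{eq:monotone}.

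Since $P_-\ge0$, the function $a\mapsto a^4\|T_\eps(a)\|^2$ is nonincreasing. By scaling, its value at $a=2\eps$ is $2^4\av{T_1(-2)T_1(2)}_{z\eps^\kappa}$. By Lemma \ref{lem:field}(d), Wick's formula and \eqref{eq:free}, this tends to $2^4\cdot2\cdot4^{-4}=1/8$.
\end{proof}

\section{The four-point function at large scales}\label{sec:wick}

Let $g_1,g_2$ be test functions with disjoint supports. By Lemma \ref{lem:field}(e) and \eqref{eq:free},
\begin{equation}\label{eq:two}
\av{J(g_1)J(g_2)}_z\underset{z\to\infty}{\longrightarrow}\xi\iint\frac{g_1(x)g_2(y)}{(x-y)^2}\,dx\,dy .
\end{equation}
We now show that the four-point function obeys Wick's formula in the same limit. With $x_{ij}=x_i-x_j$, set
\[
G_0(x)=\frac1{x_{12}^2x_{34}^2}+\frac1{x_{13}^2x_{24}^2}+\frac1{x_{14}^2x_{23}^2}.
\]

\begin{proposition}\label{prop:wick}
If $g_1,\dots,g_4\in\mathcal C_c^\infty(\C,\C)$ have disjoint supports, then
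\[
\av{J(g_1)J(g_2)J(g_3)J(g_4)}_z\underset{z\to\infty}{\longrightarrow}\xi^2\int G_0(x)\prod_{j=1}^4g_j(x_j)\,dx_j .
\]
\end{proposition}

We first represent the smeared current $J_1=J*\rho$ by a bounded operator, using the method of multiple reflections.

\begin{lemma}\label{lem:M}
The map $MA=J_1(1)\,\tau_2A$, defined on $\bigcap_{p<\infty}L^p(\mathcal F_+)$, induces a bounded operator on $\mathsf H$.
\end{lemma}

\begin{proof}
Since $J_1(1)^*=J_1(-1)$, translation invariance shows that $M$ is symmetric for $(\cdot,\cdot)$. Iterating the Cauchy--Schwarz inequality gives $\|MA\|\le\|A\|^{1-1/n}\|M^nA\|^{1/n}$ when $n$ is a power of $2$. Furthermore,
\[
\|M^nA\|\le\|A\|_{L^4}\Big\langle\prod_{j=1}^n|J_1(2j-1)|^4\Big\rangle_z^{1/4}.
\]
We bound each factor using $|w|^4\le K\sum_\pm(e^{\pm\re w}+e^{\pm\operatorname{Im}w})$ and expand the product. Each of the $4^n$ terms has the form $e^{\varphi(\operatorname{div}G)}$, with $\|G\|_{L^2}^2\le Kn$ because the supports are disjoint. By \eqref{eq:subg}, $\|M^nA\|\le K^n\|A\|_{L^4}$. Letting $n\to\infty$ gives $\|MA\|\le K\|A\|$.
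\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wick}]
\emph{Step 1: existence of a holomorphic limit.} Fix $z$, and let $S(\zeta,\eta)=e^{-(\zeta-2)P_+-(\eta-2)P_-}$. The function
\[
\Phi(\zeta,\eta)=\big(\Omega,\,M\,S(\zeta_1,\eta_1)\,M\,S(\zeta_2,\eta_2)\,M\,S(\zeta_3,\eta_3)\,M\,\Omega\big)
\]
is bounded and holomorphic for $\re\zeta_j>2$, $\re\eta_j>2$. If $\zeta_j=x_{j+1}-x_j$, then $\Phi(\zeta,\bar\zeta)=\av{\prod_jJ_1(x_j)}_z$. So Lemma \ref{lem:boost} applies with $k=4$. As $\re\eta\to\infty$, $S(\zeta,\eta)$ converges strongly to $S_0(\zeta)=e^{-(\zeta-2)P_+}\Pi$, where $\Pi$ is the orthogonal projection on $\ker P_-$. Therefore
\begin{equation}\label{eq:G}
G(x):=\lim_{R\to\infty}R^4\Big\langle\prod_{j=1}^4J_1(Rx_j)\Big\rangle_z=\big(\Omega,\,M\,S_0(\zeta_1)\,M\,S_0(\zeta_2)\,M\,S_0(\zeta_3)\,M\,\Omega\big).
\end{equation}
Any four distinct points satisfy $\re\zeta_j>2$ after a rotation, a permutation and a dilation. Hence the limit $G$ exists on all configurations of distinct points, and the convergence is locally bounded. The function $G$ is holomorphic, symmetric, translation invariant and homogeneous of degree $-4$.

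By scaling, $RJ_1(R\,\cdot)$ under $\av\cdot_z$ has the law of $J_{1/R}$ under $\av\cdot_{zR^\kappa}$. By \eqref{eq:subg}, $J_{1/R}(g)-J(g)\to0$ in $L^4$, uniformly in the activity. So the limit in the proposition exists and equals $\int G\prod g_j$. It remains to show that $G=\xi^2G_0$.

The same argument for two points, combined with \eqref{eq:two}, gives $(\Omega,MS_0(\zeta)M\Omega)=\xi\zeta^{-2}$.

\emph{Step 2: the poles.} Let $d_j=\min_{i\ne j}|x_{ij}|$. By the mean value property, $G(x)$ is the integral of $G$ against $\prod_j\rho_{d_j/3}(\cdot-x_j)$. H\"older's inequality and \eqref{eq:subg} then give
\begin{equation}\label{eq:poles}
|G(x)|\le\frac K{d_1d_2d_3d_4}.
\end{equation}
So $G$ has poles of order at most two on the diagonals, and tends to zero when one point goes to infinity.

\emph{Step 3: the double poles.} Let $G^c=G-\xi^2x_{12}^{-2}x_{34}^{-2}$. As $\zeta_2\to+\infty$, $S_0(\zeta_2)$ converges strongly to the projection on $\ker P_+\cap\ker P_-=\C\Omega$. By \eqref{eq:G} and homogeneity,
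\begin{equation}\label{eq:cluster}
G^c(-t-1,-t,t,t+1)\underset{t\to+\infty}{\longrightarrow}0 .
\end{equation}
Let $x_1\ne x_2$ lie in the left half-plane and let $s>0$. The Cauchy--Schwarz inequality in $\mathsf H$, applied to centered products of two currents, gives in the limit
\[
|G^c(x_1,x_2,1,1+s)|^2\le G^c(x_1,x_2,\theta x_2,\theta x_1)\;G^c(-1-s,-1,1,1+s).
\]
By homogeneity and \eqref{eq:cluster}, the last factor is $o(s^{-4})$ as $s\to0$. Hence $x_{34}^2(G-\xi^2G_0)$ vanishes at $(x_1,x_2,1,1)$. By translation invariance and analytic continuation, it vanishes on $\{x_3=x_4\}$, away from the other diagonals.

The symmetric function $G-\xi^2G_0$ therefore has at most simple poles. But $x_{34}(G-\xi^2G_0)$ is antisymmetric in $(x_3,x_4)$, so it vanishes on the diagonal, and there is no pole at all. Thus $G-\xi^2G_0$ is entire in $x_4$ and tends to zero at infinity by \eqref{eq:poles}. It vanishes by Liouville's theorem.
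\end{proof}

\section{Inversion of $\db$ and proof that $\xi=0$}\label{sec:inv}

The loop equation only involves test functions in the range of $\db$. The bound of Section \ref{sec:RP} removes this restriction. Recall that $v_g=\frac1{\pi x}*g$ solves $\db v_g=g$. It is smooth, with $v_g=O(|x|^{-1})$ and $\partial v_g=O(|x|^{-2})$ at infinity.

\begin{lemma}[Inversion of the loop equation]\label{lem:inv}
Let $f\in\Dn$ be such that $m_{f,z}(\C)<\infty$. Then for all $g\in\mathcal C_c^\infty(\C,\C)$,
\[
\mathcal T_{f,z}(g)=-2\pi\Big(1-\frac\beta4\Big)m_{f,z}(\partial v_g)-4\pi\av{\partial\varphi(v_gf)\,\varphi(f)}_z .
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:loop} to $\chi_Lv_g$, where $\chi_L=\chi(\cdot/L)$ and $\chi$ is a smooth cutoff equal to $1$ near $0$. As $L\to\infty$, the right-hand side converges by dominated convergence. We must show that $\mathcal T_{f,z}(v_g\db\chi_L)\to0$.

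Suppose $f$ is supported in $\{|x|<r\}$. After a rotation and a translation, the Cauchy--Schwarz inequality in $\mathsf H$ and \eqref{eq:UV} give
\[
|\av{T_\eps(w)\varphi(f)^2}_z|\le\|\varphi(f)^2\|_{L^2}\,\|T_\eps(|w|-r)\|\le K|w|^{-2},
\]
uniformly in large $|w|$ and small $\eps$. Since $v_g\db\chi_L$ is bounded in $L^1$, we get $\mathcal T_{f,z}(v_g\db\chi_L)=O(L^{-2})$.
\end{proof}

We can now show that the bound \eqref{eq:UV} is attained at large scales if $\xi>0$.

\begin{proposition}\label{prop:lower}
If $\xi>0$, then for every $z>0$,
\[
\liminf_{\eps\to0}\big\|e^{-P_-}T_\eps(1)\big\|_z^2\ge\frac18 .
\]
\end{proposition}

\begin{proof}
Let $w>1$, and let $a_1\ne a_2$ lie in the left half-plane. Choose smooth probability densities $g,g_1,g_2$ which are radial about $w,a_1,a_2$. We take them supported in small disjoint discs, the first one in $\{\re x>1\}$ and the other two in the left half-plane. Let
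\[
X=J(g_1)J(g_2)=\varphi(f_1)\varphi(f_2),\qquad f_j=-\ii\sqrt{2/\beta}\;\partial g_j .
\]

\emph{The scalar product of $X$ with $T$.} By polarization, $X$ is a finite linear combination of squares $\varphi(f)^2$ with $f\in\Dn$. By \eqref{eq:mass}, there is a sequence $z_k\to\infty$ along which $m_{f,z_k}(\C)\to0$ for each of these finitely many $f$. The polarized form of Lemma \ref{lem:inv} gives
\[
I_k:=\lim_{\eps\to0}\av{XT_\eps(g)}_{z_k}=2\pi\av{J(v_g\partial g_1)J(g_2)+J(v_g\partial g_2)J(g_1)}_{z_k}+o(1).
\]
In the left half-plane, $v_g(x)=1/(\pi(x-w))$. Put $u_j=1/(a_j-w)$, so that $u_1-u_2=-(a_1-a_2)u_1u_2$. By \eqref{eq:two}, an integration by parts and the mean value property,
\begin{equation}\label{eq:overlap}
\lim_{k\to\infty}I_k=2\xi\Big(\frac{u_1^2+u_2^2}{(a_1-a_2)^2}+\frac{2(u_1-u_2)}{(a_1-a_2)^3}\Big)=2\xi\,u_1^2u_2^2 .
\end{equation}

\emph{The norm of $X$.} Let $N_k=\|X^*-\av{X^*}_{z_k}\|_{z_k}$. By Proposition \ref{prop:wick} and \eqref{eq:two},
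\begin{equation}\label{eq:norm}
\lim_{k\to\infty}N_k^2=\frac{\xi^2}{(a_1-\theta a_1)^2(a_2-\theta a_2)^2}+\frac{\xi^2}{(a_1-\theta a_2)^2(a_2-\theta a_1)^2}.
\end{equation}

\emph{Conclusion.} Write $z_k=zR_k^\kappa$. The translations are contractions on $\mathsf H$, so $\|T_\eps(g)\|\le\|T_\eps(1)\|$. Since $\av{T_\eps(g)}_{z_k}=0$, the Cauchy--Schwarz inequality, scaling and \eqref{eq:monotone} give, for $R_k^2\ge2$,
\[
|\av{XT_{\eps/R_k}(g)}_{z_k}|\le N_k\,\|T_{\eps/R_k}(1)\|_{z_k}=N_k\,R_k^2\,\|T_\eps(R_k)\|_z\le N_k\,\big\|e^{-P_-}T_\eps(1)\big\|_z .
\]
Let $\eps\to0$, then $k\to\infty$, and finally $w\to1$ and $a_1,a_2\to-1$. The limit \eqref{eq:overlap} tends to $\xi/8$ and the limit \eqref{eq:norm} to $\xi^2/8$. Hence
\[
\frac{\xi^2}{64}\le\frac{\xi^2}8\,\liminf_{\eps\to0}\big\|e^{-P_-}T_\eps(1)\big\|_z^2 ,
\]
and we divide by $\xi^2$.
\end{proof}

\begin{theorem}[The dielectric constant is infinite]\label{thm:xi}
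We have $\xi=0$.
\end{theorem}

\begin{proof}
Assume that $\xi>0$, and fix $z>0$. By \eqref{eq:UV} and Proposition \ref{prop:lower},
\[
\big(T_\eps(1),(1-e^{-2P_-})T_\eps(1)\big)\underset{\eps\to0}{\longrightarrow}0 .
\]
For $\re a>1$, \eqref{eq:semigroup} gives $\db T_\eps(a)=-P_-\tau_{a-1}T_\eps(1)$ in $\mathsf H$. For $b>0$ we have $p^2e^{-2bp}\le K_b(1-e^{-2p})$ on $[0,\infty)$. Therefore $\|\db T_\eps(a)\|\to0$, locally uniformly in $O=\{\re a>1\}$.

Let $f\in\Dn$ be supported in the left half-plane, with $m_{f,z}(\C)<\infty$. For $v\in\mathcal C_c^\infty(O,\C)$ we get $\mathcal T_{f,z}(\db v)=0$, and $vf=0$. So \eqref{eq:loop} reduces to $m_{f,z}(\partial v)=0$. Since $m_{f,z}$ is real, its gradient vanishes in $O$. Since it is finite, $m_{f,z}(O)=0$.

Now take real test functions $u$ supported in $O$ and $w$ supported in the left half-plane, and let $f=-\Delta w/(2\pi\beta)$. By scaling, $m_{f_R,z}(\C)=m_{f,zR^\kappa}(\C)$, which is finite for almost every $R>0$ by \eqref{eq:mass}. For such $R$, the previous paragraph and \eqref{eq:response} give $\E_z[\qq(u)\qq(w(\cdot/R))]=0$. By continuity this also holds for $R=1$. Hence $s_z=0$ almost everywhere on $O$, and so on $\{|x|>1\}$ by rotation invariance.

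This is true for every $z$, so by scaling $s_z=0$ almost everywhere. Then \eqref{eq:defs}, \eqref{eq:laplace} and \eqref{eq:fu} give, for any test function $u$,
\[
n_zR^2\int u^2=\E_z\big[\qq(u(\cdot/R))^2\big]\le\sigma^2(u).
\]
Letting $R\to\infty$ contradicts $n_z>0$.
\end{proof}

\section{Laplace transform and completion of the proof of Theorem \ref{thm:main}}\label{sec:end}

\begin{proof}[Proof of (i)]
Let $f=-\Delta u/(2\pi\beta)$. By \eqref{eq:laplace} and \eqref{eq:fu},
\[
\E_{D,z}\big[e^{\qq(u(\cdot/R))}\big]=e^{\sigma^2(u)/2}F_{D,z}(f_R).
\]
By Lemma \ref{lem:ginibre} and scaling,
\[
1\ge F_{D,z}(f_R)\ge F_z(f_R)\ge1-\tfrac12Q_{zR^\kappa}(f).
\]
The right-hand side does not depend on $D$, and tends to $1$ by Theorem \ref{thm:xi}. Letting $D\uparrow\C$ gives the same bounds under $\P_z$. Convergence in law follows by applying this to all real multiples of $u$.
\end{proof}

\begin{proof}[Proof of (ii)]
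By \eqref{eq:laplace}, it suffices to show that $Q_{D,z}(f)\to0$. If $f'=\Delta u$ with $u\in\mathcal C_c^\infty(D,\R)$, then $Q_{D,z}(f')\le Q_z(f')\to0$. Since $\mathcal C_c^\infty(D)$ is dense in $H_0^1(D)$, we can choose such an $f'$ with $C_D(f-f',f-f')$ arbitrarily small. We conclude using $Q_{D,z}(f-f')\le C_D(f-f',f-f')$.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $u$ be real and supported in the right half-plane, and let $f=-\Delta u/(2\pi\beta)$. Then $C(f\circ\theta,f)=0$, so the polarized form of \eqref{eq:laplace} gives
\[
\E_z[\qq(u\circ\theta)\,\qq(u)]=-\|\varphi(f)\|^2\le0 .
\]
Taking for $u$ a radial mollifier and using invariance under isometries, we get $s_z\le0$ almost everywhere.

Now let $u\ge0$ be a nonzero radial test function. By \eqref{eq:defs},
\[
\Sigma_R:=\E_z\big[\qq(u(\cdot/R))^2\big]=R^2\Big(n_z\int u^2-\int|s_z(y)|\,(u*u)(y/R)\,dy\Big).
\]
By \eqref{eq:laplace} and Theorem \ref{thm:xi}, $\Sigma_R\to\sigma^2(u)$. In particular the bracket tends to zero. Fatou's lemma shows that $s_z$ is integrable, and dominated convergence then gives $\int|s_z|=n_z$. We can thus write
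\[
\Sigma_R=\frac12\int|s_z(y)|\;R^2\,\|u(\cdot+y/R)-u\|_{L^2}^2\,dy .
\]
The factor $R^2\|u(\cdot+y/R)-u\|_{L^2}^2$ is bounded by its limit, which is $\frac12|y|^2\int|\nabla u|^2$. Hence
\[
\sigma^2(u)=\frac14\int|y|^2|s_z(y)|\,dy\int|\nabla u|^2,
\]
which is the second sum rule.
\end{proof}

We finish with the screening of external charges. By \eqref{eq:laplace}, $-\beta^{-1}\ln F_z(b)$ is the free energy needed to insert a fixed neutral charge distribution $b$ into the infinite plasma. For two opposite charges at distance $|a|$, this energy grows like $\ln|a|$ in the vacuum.

\begin{corollary}\label{cor:external}
For all $z>0$ and all $f\in\mathcal C_c^\infty(\C,\R)$, whatever its total charge,
\[
0\le-\ln F_z\big(f-f(\cdot-a)\big)=o(\ln|a|)\qquad\text{as }|a|\to\infty .
\]
\end{corollary}

\begin{proof}
By \eqref{eq:product}, $F_z(2b)\ge F_z(b)^4$. Iterating gives $F_z(b)\ge e^{-Q_z(b)/2}$. As in the proof of Lemma \ref{lem:field}(e),
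\[
Q_z(b)=\frac\beta{2\pi}\int\chi_z(|k|)\,\frac{|\hat b(k)|^2}{|k|^2}\,dk,\qquad 0\le\chi_z\le1 .
\]
For $R\ge1$, scaling and monotonicity give $\chi_z(|k|/R)=\chi_{zR^\kappa}(|k|)\le\chi_z(|k|)$ almost everywhere. So $\chi_z$ can be chosen nondecreasing, and $\chi_z(0^+)=\xi=0$. For $b=f-f(\cdot-a)$ we have $|\hat b(k)|\le|\hat f(k)|\min(2,|a||k|)$. The integral is therefore $o(\ln|a|)$.
\end{proof}

\appendix

\section{Appendix: proof of Lemma \ref{lem:stab}}\label{app}

We combine Onsager's electrostatic inequality with the nearest-neighbor integration of \cite{GP}. Let
\[
r_j=\frac12\min\Big(\dist(x_j,\partial D),\ \min_{i\ne j}|x_i-x_j|\Big),\qquad w_n=\prod_{j=1}^nr_j^{-\beta/2}.
\]
For a configuration in $D_\eps^n$, spread the $j$-th charge over the circle of radius $r_j'=\max(r_j,\eps)$ instead of $\eps$. This changes no pair interaction. Indeed, if $r_i'>\eps$, then $r_i'$ and $r_j'$ are both at most $|x_i-x_j|/2$, and the mean value property applies. Since $g_D$ is a positive definite kernel, $2H_D^\eps-\sum_j\ln r_j'\ge0$. Hence $e^{-\beta H_D^\eps}\le w_n$. For a given configuration, $H_D^\eps=H_D$ when $\eps$ is small, so $e^{-\beta H_D}\le w_n$ as well.

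The discs of center $x_j$ and radius $r_j$ are disjoint and contained in $D$. So $\sum_jr_j^2\le|D|/\pi$, and
\[
w_n\le K^n\prod_jr_j^{-\beta/2}e^{-nr_j^2}.
\]
Draw an arrow from each particle to the nearest object, which is either another particle or the wall. For almost every configuration, all cycles of this graph have length two. Fix the graph and integrate the particles one at a time, starting from the leaves.
\begin{itemize}
\item A particle which points to another particle and is not in a cycle contributes at most $Kn^{\beta/4-1}$.
\item A cycle contributes at most $Kn^{\beta/2-1}$, because $\beta<2$.
\item A particle which points to the wall contributes at most $K$, because $\beta/2<1$.
\end{itemize}
There are at most $4^nn^{a+b}$ graphs with $a$ particles of the first kind and $b$ cycles. Since $a+2b\le n$, summing over $a$ and $b$ gives $\int w_n\le K^nn^{\beta n/4}$. \qed

\end{document}
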